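\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{latexsym,amssymb,amsmath}

\newcommand{\Galg}{\mathbf{G}}
\newcommand{\Gb}{\breve{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Rb}{\overline{\mathcal{R}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qab}{\mathbb{Q}^{\rm ab}}
\newcommand{\s}{\sigma}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cyc}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
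\newtheorem{example}{Example}[section]
\newenvironment{proof}{\noindent{\bf Proof} ---\ }{\hfill$\Box$\medskip}

\title{\bf Shintani descents of semisimple groups over local fields,
in all degrees and for all inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Galg$ be any semisimple group over any non-archimedean local field $E$.
We attach to each Galois-stable irreducible representation over an unramified
extension of $E$ a Shintani descent, which is a combination of characters of the
pure inner forms of $\Galg$. In bounded depth, the descents of all irreducible
representations in all degrees span only finitely many lines on the elliptic set.
Those of the discrete series lie in finite orthonormal systems which depend
periodically on the degree. This yields almost characters, roots of unity and
Fourier matrices which involve all the pure inner forms at once.
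\end{abstract}

\section{Introduction}

Let $\mathbf H$ be a connected reductive group over a finite field, with Frobenius
map $\s$. An irreducible character of $\mathbf H^{\s^m}$ which is stable under $\s$
gives a class function on $\mathbf H^\s$, its Shintani descent. Digne and
Michel~\cite{DM} related these functions to Lusztig's almost characters, Fourier
matrices and eigenvalues of Frobenius. Brunat~\cite{Br} computed them for the Suzuki
groups, in order to determine the eigenvalues and to obtain a Fourier matrix in a
case where Lusztig's construction gives none.

The merit of this approach is that it presupposes no parametrization of the
characters. It is therefore natural to try it for a group over a local field.
There, almost characters and Fourier transforms have been proposed for unipotent
representations by Lusztig~\cite{Lu}, Ciubotaru and Opdam~\cite{CO}, and Aubert,
Ciubotaru and Romano~\cite{ACR}. These proposals start from Langlands parameters or
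from character sheaves on reductive quotients. Our aim is to treat arbitrary depth
and arbitrary residue characteristic.

Let $E$ be a non-archimedean local field with residue field $\F_q$. Let $\breve E$
be the completion of its maximal unramified extension, $\s$ the Frobenius
automorphism, and $E_m$ the fixed field of $\s^m$. Let $\Galg$ be a connected
semisimple $E$-group. If $\delta\s$ is a compact element of
$\Galg(E_m)\rtimes\Gal(E_m/E)$, then the $\s$-centralizer of $\delta$ in
$\Galg(\breve E)$ is the group of $E$-points of a pure inner form of $\Galg$. It
contains
$$N\delta=\delta\,\s(\delta)\cdots\s^{m-1}(\delta).$$
Thus $N\delta$ is a well defined conjugacy class of a well defined inner form, and
not only a stable class. Fix an integer $r\geq0$. Let $\Rb$ be the space spanned by
the irreducible characters of depth $\leq r$ of all the pure inner forms of $\Galg$
over $E$, modulo properly induced characters. It has finite dimension, and the
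Euler--Poincar\'e pairing is a scalar product on it.

The paper has four further sections. Section~2 collects definitions and known
results. Section~3 is about algebraic groups over finite fields. In Section~4 we
construct the descents over $E$, and in Section~5 we draw the consequences. The
outcome is the following.

\begin{theorem}\label{main}
Let $\Pi$ run over the $\s$-stable irreducible representations of depth $\leq r$ of
the groups $\Galg(E_m)$, $m\geq1$, and of their pure inner forms. Let $\Theta_\Pi$
denote the twisted character.
\begin{enumerate}
\item There is a finite linear combination $\Sh_m\Theta_\Pi$ of irreducible
characters of depth $\leq r$ of the pure inner forms of $\Galg$ over $E$ such that
$$\Theta_\Pi(\delta\s)=(\Sh_m\Theta_\Pi)(N\delta)$$
whenever $\delta\s$ is compact and $N\delta$ is regular semisimple. The map $\Sh_m$
is an isometry for the Euler--Poincar\'e pairings, and for each $m$ the descents
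span $\Rb$.
\item All the classes of the $\Sh_m\Theta_\Pi$ in $\Rb$, for all $m$ together, lie
on finitely many lines.
\item There are an integer $m_0$ and finite orthonormal sets $\mathcal U_a\subset\Rb$,
$a\in\Z/m_0\Z$, with the following property. If $\Pi$ is a discrete series in degree
$m\equiv a$, then the class of $\Sh_m\Theta_\Pi$ is an element of $\mathcal U_a$
times a root of unity. For fixed $m$, different $\Pi$ give different elements.
\item The elements obtained in this way for all sufficiently divisible $m$ taken
together, which we call almost characters, are eigenvectors of the twisting
operator. Their eigenvalues are roots of unity.
\end{enumerate}
\end{theorem}

The formula in (1) is written for $\Galg(E_m)$ itself; the notation for its inner
forms is introduced in \S\ref{pairs}. The proof is local and uses neither endoscopic
transfer nor Langlands parameters.

Several ingredients are borrowed. Lang's theorem was applied to compact open
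subgroups for base change by Kottwitz~\cite{Ko1}, and at congruence level by
Scholze~\cite{Sc}. The description of Shintani descent by commuting pairs, which
takes care of the inner forms, is Deshpande's~\cite{De1}. We pass from a group to the
stabilizers of facets with the resolutions of Schneider and Stuhler~\cite{SS}. The
finite quotients of these stabilizers are neither reductive nor connected. For such
groups we need the periodicity of Shintani descent. It was studied in the reductive
case by Kawanaka~\cite{Ka} and Shoji~\cite{Sh}, and proved by
Deshpande~\cite{De1,De2} when the identity component is solvable. Section~3 contains
a proof for all affine algebraic groups.

Three questions are left open. We do not prove that the almost characters are
endoscopic. We do not identify them with those of~\cite{Lu,ACR} in the unipotent
case. Nor do we show that each of them comes from a discrete series in \emph{every}
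sufficiently divisible degree.

\section{Generalities}

Representations are smooth and complex. We write $\A$ for the ring of integers of
$\Qab$.

\subsection{Shintani descents}

\subsubsection{Commuting pairs}\label{pairs}
A \emph{graded group} is a group $\hat\Gamma$ with a surjective homomorphism
$\deg:\hat\Gamma\to\Z$. Its kernel is denoted by $\Gamma$, and centralizers are
written as exponents. For $m\geq0$ put
$$X_m(\hat\Gamma)=\{(x,y)\mid \deg x=1,\ \deg y=m,\ xy=yx\}.$$
The \emph{Shintani correspondence} is the $\Gamma$-equivariant bijection
$$N_m:X_m(\hat\Gamma)\to X_0(\hat\Gamma),\qquad (x,y)\mapsto(x,x^my^{-1}).$$
A pair and its image generate the same subgroup. If
$\hat\Gamma=\Gamma\rtimes\cyc\s$, then $N_m(\delta\s,\s^m)=(\delta\s,N\delta)$.

Let $m\geq1$ and let $y$ occur in a pair of $X_m(\hat\Gamma)$. The group
$\widetilde\Gamma^y=\hat\Gamma^y/\cyc y$ is an extension of $\Z/m\Z$ by $\Gamma^y$.
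The elements $x$ paired with $y$ form a coset which generates the quotient; we call
it the \emph{outer coset}. An irreducible representation of $\Gamma^y$ is
\emph{stable} if it is invariant under $\widetilde\Gamma^y$. It then has extensions
to $\widetilde\Gamma^y$, whose characters on the outer coset differ by $m$-th roots
of unity.

An invariant function on $X_0(\hat\Gamma)$ is a family of class functions on the
groups $\Gamma^x$. We also have the bijection $\iota:X_0\to X_1$,
$(x,\gamma)\mapsto(\gamma x,x)$, under which the outer coset becomes $\Gamma^x$.
Definitions and statements made for $m=1$ are carried over to $m=0$ by $\iota$. Note
that $\iota$ is not the inverse of $N_1$. Their composite is the \emph{twisting map}
$$t=N_1\circ\iota:(x,\gamma)\mapsto(x\gamma,\gamma).$$

\subsubsection{Algebraic groups}\label{alg}
We say that $\hat\Gamma$ is \emph{algebraic} if $\Gamma$ is the group of
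$\overline\F_q$-points of an affine algebraic group, possibly disconnected, on which
the elements of degree $1$ act as Frobenius maps over $\F_q$. By Lang's theorem, the
elements of a given positive degree then form finitely many $\Gamma$-classes and have
finite centralizers in $\Gamma$. We give the invariant functions on $X_m$ the scalar
product
$$\cyc{f,f'}=\sum_{(x,y)\in X_m/\Gamma}\frac{f(x,y)\overline{f'(x,y)}}{|\Gamma^{x,y}|},$$
which is preserved by $N_m$ and $\iota$. Let $V$ be the space of invariant functions
on $X_0$.

Let $m\geq1$. A stable irreducible character $\chi$ of $\Gamma^y$, with an extension
$\widetilde\chi$, gives the invariant function $(x,y)\mapsto\widetilde\chi(x)$,
extended by zero to the other classes of $y$. Let $s_\chi\in V$ be its transport by
$N_m$. The $s_\chi$ form an orthonormal basis of $V$. Put
$$L_m=L_m(\hat\Gamma)=\bigoplus_\chi\A\,s_\chi .$$
By Clifford theory, the character of any finite-dimensional representation of a
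finite group $\hat\Gamma^y/\cyc{y^n}$, restricted to the elements of degree $1$,
gives an element of $L_m$.

Let $e=e(\hat\Gamma)$ be the least common multiple of the $|\Gamma^x|$, $\deg x=1$.
Since $x^my^{-1}\in\Gamma^x$, the elements of the outer coset have order dividing
$me$.

\subsubsection{Vectors of norm one}
\begin{lemma}\label{kron}
Let $V$ be a space of functions on a finite set, stable under $\Aut(\C)$. Let
$[\ ,\ ]$ be a positive semi-definite Hermitian form on $V$ such that
$[\tau v,\tau v']=\tau[v,v']$ for $\tau\in\Aut(\C)$ and all $v,v'$ with values in
$\Qab$. Let $v,v'$ be two such functions, of norm $1$, with $[v,v']\in\A$. Then either
$[v,v']=0$, or $v-\zeta v'$ lies in the radical for some root of unity $\zeta$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, all conjugates of $\zeta=[v,v']$ have absolute
value at most $1$. By Kronecker's theorem $\zeta$ is $0$ or a root of unity. In the
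second case $v-\zeta v'$ has norm $0$.
\end{proof}

\subsection{Semisimple groups over a local field}

\subsubsection{The building}\label{building}
Put $\Gb=\Galg(\breve E)$. The graded group $\hat G=\Gb\rtimes\cyc\s$ acts by
isometries on the building $\BB$ of $\Gb$. Let $\hat P_F$ be the stabilizer of a
facet $F$. Let $\FF$ be the set of facets whose stabilizer contains an element of
degree $1$, and let $\FF_0$ be a set of representatives of the finitely many
$\Gb$-orbits in $\FF$.

For an integer $n\geq0$ and $z\in F$, let $U_F^{(n)}$ be the Moy--Prasad subgroup
$\Gb_{z,n+}$. Here the value group of $E$ is $\Z$, and tori carry the minimal
congruent filtration. This group does not depend on $z$. We put $U_F=U_F^{(r)}$. We
use the following facts from Bruhat--Tits theory; see~\cite{KP}, and~\cite{Ko2} for
the inner forms.

\begin{itemize}
\item[(B1)] The group $U_F^{(n)}$ is normal in $\hat P_F$. Its fixed points form a
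convex subcomplex $\Sigma_{F,n}$ of $\BB$ containing $F$, and these subcomplexes
exhaust $\BB$ as $n$ grows.
\item[(B2)] Let $\hat P$ be $\hat P_F$, or $\hat P_F\cap\hat P_{F'}$ with
$F\subset\overline{F'}$, and suppose that it contains an element of degree $1$. Then
$\hat P$ is the inverse limit of the algebraic graded groups $\hat P/U_F^{(n)}$, and
the groups $U_F^{(n)}/U_F^{(n')}$ are connected. (In mixed characteristic one uses
the Greenberg functor; passing to perfections changes nothing below.)
\item[(B3)] The elements $y$ of degree $m\geq1$ which fix a point of $\BB$ form
finitely many $\Gb$-classes, indexed by $H^1(E_m,\Galg)$. The centralizer
$G^y=\Gb^y$ is the group of $E_m$-points of the corresponding pure inner form. Its
building is $\BB^y$, its facets are the sets $F^y$ with $yF=F$, and its Moy--Prasad
subgroups are the $(U_F^{(n)})^y$.
\end{itemize}

For $y=\s^m$ we have $G^y=\Galg(E_m)$ and
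$\widetilde G^y=\Galg(E_m)\rtimes\Gal(E_m/E)$. An irreducible representation of $G^y$
has \emph{depth $\leq r$} if it has a non-zero $U_F^y$-fixed vector for some $F$.

The complex $\Sigma_{F,n}\cap\BB^y$ is finite when $yF=F$. Otherwise it would contain
a geodesic ray, and the open subgroup $(U_F^{(n)})^y$ would lie in a proper parabolic
subgroup.

\subsubsection{Resolutions and extension groups}\label{ext}
\begin{itemize}
\item[(H1)] Let $\Pi$ be a representation of $G^y$ and $\Sigma$ a convex subcomplex
of $\BB^y$. The oriented chain complex of $\Sigma$ with coefficients
$F^y\mapsto\Pi^{U_F^y}$ has homology only in degree $0$, where it is the sum of these
subspaces of $\Pi$ (\cite{SS}, \cite[Theorem~2.4]{MS}). For $\Sigma=\BB^y$ and $\Pi$
irreducible of depth $\leq r$, it is a projective resolution of $\Pi$.
\item[(H2)] If $\Pi,\Pi'$ are discrete series, then $\Ext^i_{G^y}(\Pi',\Pi)=0$ for
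$i>0$ (\cite{Me}).
\item[(H3)] The form $\sum_i(-1)^i\dim\Ext^i$ on the complexified Grothendieck group
of $G^y$ is positive semi-definite. Its radical is spanned by properly induced
representations.
\end{itemize}
The theorem of~\cite{MS} is stated for consistent systems of idempotents. The groups
$U_F^y$ give such a system by their decomposition into root subgroups. Statement (H3)
follows from the $R$-group formula of Opdam and Solleveld~\cite{OS}, valid in every
characteristic, together with the Langlands classification and~\cite[\S2]{Ar}.

\section{The Shintani descents of algebraic groups}

In this section $\hat\Gamma$ is an algebraic graded group.

\begin{theorem}\label{period}
There is an integer $m_0$ dividing a power of $e$ such that $L_m$ depends only on $m$
modulo $m_0$.
\end{theorem}

\subsection{Degrees prime to $e$}

For $n$ prime to $e$ put $(\psi^nf)(x,\gamma)=f(x,\gamma^n)$. This is a unitary
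operator on $V$ which depends only on $n$ modulo $e$. The next lemma is in the spirit
of the Glauberman correspondence.

\begin{lemma}\label{coprime}
If $n$ is prime to $e$, then $\psi^nL_{nm}=L_m$.
\end{lemma}

\begin{proof}
If $N_m(x,y)=(x,\gamma)$, then $N_{nm}(x,y^n)=(x,\gamma^n)$. Let $s_{\chi'}$ be a
basis element of $L_{nm}$. For fixed $y$, the function $\psi^ns_{\chi'}\circ N_m$ is
therefore zero or the restriction of $\widetilde\chi'$ to the subgroup
$\hat\Gamma^y/\cyc{y^n}$. Hence $\psi^ns_{\chi'}\in L_m$. By Lemma~\ref{kron}, the
orthonormal basis $(\psi^ns_{\chi'})$ agrees with $(s_\chi)$ up to roots of unity.
\end{proof}

\begin{lemma}\label{remove}
Let $j$ be a prime and $M=j^bM'$, with $j\nmid M'$ and $e\mid M'$. Suppose that, for
$m$ prime to $j$, the module $L_m$ depends only on $m$ modulo $M$. Then, for all $m$,
it depends only on $m$ modulo $M'$.
\end{lemma}

\begin{proof}
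Let $m\equiv m'\pmod{M'}$ be prime to $j$. Choose $n\equiv1\pmod{M'}$ with
$nm\equiv m'\pmod{j^b}$. Then $\psi^n=1$, so $L_m=L_{nm}=L_{m'}$.

Now let $m=j^am_1$ with $j\nmid m_1$. Choose $n$ prime to $j$ with
$n\equiv j^a\pmod{M'}$. Then $\psi^n=\psi^{j^a}$, so $L_m=L_{nm_1}$ by
Lemma~\ref{coprime}. Moreover $nm_1$ is prime to $j$ and congruent to $m$ modulo
$M'$.
\end{proof}

\subsection{A finite set of tensors}

Fix a prime $j\nmid e$. Fix $\tau\in\Gal(\Qab/\Q)$ which raises the roots of unity of
order prime to $j$ to the power $j$. Let $m$ be prime to $j$. On the outer coset we
then have
\begin{equation}\label{power}
\widetilde\chi(x^j)=\tau\widetilde\chi(x).
\end{equation}
The unit vector
$$\Xi_\chi=s_\chi^{\otimes j}\otimes\overline{\tau s_\chi}\ \in V^{\otimes(j+1)}$$
does not depend on the choice of the extension $\widetilde\chi$.

\begin{lemma}\label{tensors}
Let $m$ and $m'$ run over the integers prime to $j$.
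\begin{enumerate}
\item Only finitely many tensors $\Xi_\chi$ occur.
\item If $\chi,\chi'$ belong to the degrees $m,m'$ and $\Xi_\chi=\pm\Xi_{\chi'}$, then
$s_{\chi'}$ is $s_\chi$ times a root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $m$, the group $\Gal(\Qab/\Q)$ permutes the $\Xi_\chi$, whose number is
$\dim V$. So their values are algebraic integers of degree at most $\dim V$. Since
$|s_\chi|^2\leq e$, all conjugates of these values are bounded by $e^{(j+1)/2}$. There
are only finitely many such numbers.

In (2) we have $s_{\chi'}=us_\chi$ with $u\in\Qab$ and $u\bar u=1$. Then
$u^j\,\overline{\tau u}=\pm1$, that is, $\tau u=\pm u^j$. If $\tau^k$ fixes $u$, with
$k\geq1$, we get $u=\pm u^{j^k}$.
\end{proof}

\subsection{Counting points}

By a \emph{recurrent sequence} we mean a sequence $m\mapsto\sum P_\alpha(m)\alpha^m$,
where the sum is finite, the $P_\alpha$ are polynomials and the $\alpha$ are non-zero.

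\begin{proposition}\label{count}
There are tensors $T_m\in V^{\otimes(j+1)}$, $m\geq1$, whose values are rational
recurrent sequences in $m$, such that for $m$ prime to $j$
$$T_m=\sum_\chi c_\chi\,\Xi_\chi\qquad\text{with all }c_\chi>0.$$
\end{proposition}

\begin{proof}
Choose an element $\s$ of degree $1$ and a set $C$ of representatives of
$\Gamma/\Gamma^\circ$. By Lang's theorem, each element of degree $m$ is conjugate to
some $c\s^m$ with $c\in C$. Define $T_m$ by
$$\cyc{f_1\otimes\dots\otimes f_j\otimes f_0,\,T_m}
=\sum_{c\in C}\ \sum_{x_0,\dots,x_j}\ \prod_{i=0}^jf_i\bigl(N_m(x_i,c\s^m)\bigr).$$
The inner sum is over the elements of degree $1$ which commute with $c\s^m$ and
satisfy $x_1\cdots x_j=x_0^j$.

Fix $y=c\s^m$ and expand $f_1,\dots,f_j$ in the basis $(s_\chi)$. By Schur's relations,
the convolution of $j$ functions $\widetilde\chi_i$ on the outer coset vanishes unless
all $\chi_i$ are equal to one $\chi$. In that case it is
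$(|\Gamma^y|/\chi(1))^{j-1}\widetilde\chi$ on the coset of degree $j$. We evaluate it
at $x_0^j$ and use~(\ref{power}). For $m$ prime to $j$, the contribution of $y$ to
$T_m$ is thus $\sum_\chi|\Gamma^y|^j\chi(1)^{1-j}\,\Xi_\chi$, where $\chi$ runs over
the stable characters of $\Gamma^y$. This proves the formula.

Now let $f_i$ be the characteristic function of the class of $(b_i,\gamma_i)\in X_0$.
Consider the variety
$$Y=\{(z_0,\dots,z_j)\in\Gamma^{j+1}\mid
(z_1^{-1}b_1z_1)\cdots(z_j^{-1}b_jz_j)=z_0^{-1}b_0^{\,j}z_0\}.$$
It is stable under the maps $\Phi:(z_i)\mapsto(b_iz_i\s^{-1})$ and
$g_c:(z_i)\mapsto(\gamma_i^{-1}z_ic^{-1})$. Put $x_i=z_i^{-1}b_iz_i$ and $y=c\s^m$. The
point $(z_i)$ is fixed by $g_c\Phi^m$ if and only if
$z_iyz_i^{-1}=\gamma_i^{-1}b_i^m$ for all $i$. This says exactly that $x_i$ commutes
with $y$ and that $z_i$ conjugates $N_m(x_i,y)$ to $(b_i,\gamma_i)$. So the inner sum
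equals
$$|Y^{g_c\Phi^m}|\cdot\prod_i|\Gamma^{b_i,\gamma_i}|^{-1}.$$
The map $g_c\Phi^m$ is the composite of a two-sided translation and the Frobenius map
$\s^m$ of $\Gamma^{j+1}$. Hence it is a Frobenius map of $Y$. By Grothendieck's trace
formula,
$$|Y^{g_c\Phi^m}|=\sum_i(-1)^i\Tr\bigl((\Phi^*)^mg_c^*,\,H^i_c(Y,\overline\Q_\ell)\bigr).$$
As $\Phi^*$ is invertible, this is a recurrent sequence.
\end{proof}

\subsection{Proof of Theorem~\ref{period}}

For $m$ prime to $j$ let $S_m$ be the set of the $\Xi_\chi$ in degree $m$. By
Lemma~\ref{tensors} only finitely many sets $S$ occur. For each of them, the condition
that $T_m$ lies in the real span of $S$ is the vanishing of finitely many recurrent
sequences. By the Skolem--Mahler--Lech theorem~\cite{Le}, there is a multiple $M$ of
$je$ with the following property: on every class modulo $M$, each of these sequences
is either identically zero or has finitely many zeros.

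Consider a class modulo $M$ which is prime to $j$. Some set $S=S_{m'}$ occurs for
infinitely many degrees in this class. Hence $T_m$ lies in the real span of $S_{m'}$
for every $m$ in the class:
$$\sum_\chi c_\chi\,s_\chi^{\otimes j}\otimes\overline{\tau s_\chi}
=\sum_{\chi'}d_{\chi'}\,s_{\chi'}^{\otimes j}\otimes\overline{\tau s_{\chi'}},
\qquad d_{\chi'}\in\mathbb R.$$
The $\overline{\tau s_\chi}$ form a basis of $V$. Contracting the last factor, we see
that each $s_\chi^{\otimes j}$ is a combination of the $s_{\chi'}^{\otimes j}$. Since
$j\geq2$, the vector $s_\chi$ is proportional to one of the $s_{\chi'}$. Comparing
coefficients gives $c_\chi\Xi_\chi=d_{\chi'}\Xi_{\chi'}$, so
$\Xi_\chi=\pm\Xi_{\chi'}$. Lemma~\ref{tensors} now shows that $L_m=L_{m'}$.

Finally we apply Lemma~\ref{remove}, first to $j$ and then to every other prime factor
of $M$ which does not divide $e$.\hfill$\Box$

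\section{The Shintani descents over a local field}

\subsection{Shintani correspondence}

Let $X_m^c$ be the union of the $X_m(\hat P_F)$ for $F\in\FF$. It consists of the pairs
which have a common fixed point in $\BB$, so $N_m(X_m^c)=X_0^c$. Let $m\geq1$. For $y$
as in (B3), the $x$ with $(x,y)\in X_m^c$ are the compact elements of the outer coset
of $\widetilde G^y$. They form an open and closed subset.

A \emph{generalized function} on this subset is a linear form on the locally constant
measures with compact support. Let $\DD_m$ be the space of $\Gb$-equivariant families,
indexed by $y$, of such generalized functions. The space $\DD_0$ is defined by means of
$\iota$. Its elements are the invariant generalized functions on the compact elements
of the pure inner forms of $\Galg$ over $E$.

The \emph{truncation} $\theta_F$ of $\theta\in\DD_m$ is the function on
$X_m(\hat P_F/U_F)$ obtained by averaging $\theta$ over the cosets of $U_F^y$. We also
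regard it as a function on $X_m(\hat P_F)$.

\begin{proposition}\label{descent}
The map $N_m$ induces an isomorphism $\Sh_m:\DD_m\to\DD_0$ such that
$(\Sh_m\theta)_F\circ N_m=\theta_F$ for all $F\in\FF$. If $\Sh_m\theta$ is a locally
constant function on an invariant open set, then $\theta=(\Sh_m\theta)\circ N_m$ on the
inverse image of this set.
\end{proposition}

\begin{proof}
Let $\hat P$ be as in (B2), and put $U=U_F^{(n)}$. Lang's theorem holds in $U$ for every
$y\in\hat P$ of positive degree. Hence the classes of such elements in $\hat P$ and in
$\hat P/U$ correspond bijectively, and $(\hat P/U)^y=\hat P^y/U^y$.

It follows that the locally constant invariant functions on $X_m(\hat P)$ are those
inflated from some $X_m(\hat P/U)$. It also follows that the scalar products of
\S\ref{alg} for the various $n$ all agree with the one defined by the Haar probability
measures of the groups $P^y$. So $N_m$ induces an isometry between the locally constant
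invariant functions on $X_m(\hat P)$ and on $X_0(\hat P)$.

Through the scalar product, the invariant generalized functions form the dual space. We
extend the isometry to them by transposition. The extension is weakly continuous and
commutes with averaging over $U$. It is compatible with restriction from $\hat P_F$ or
$\hat P_{F'}$ to $\hat P_F\cap\hat P_{F'}$, for incident facets. Indeed this is clear for
locally constant functions, and a generalized function is the weak limit of its
averages.

It remains to see that an element of $\DD_m$ is the same thing as a $\Gb$-equivariant
family of generalized functions on the $X_m(\hat P_F)$, $F\in\FF$, which agree on the
intersections for incident facets. Suppose that $x$ and $y$ both stabilize two facets
$F$ and $F'$. They fix the segment joining the barycentres, so they stabilize every facet
which this segment meets. Two consecutive such facets are incident. The members of the
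family therefore agree on all intersections, and they glue.

The last assertion is checked on test functions supported in the given open set.
\end{proof}

\subsection{Descents of characters}

Let $\Pi$ be a stable irreducible representation of $G^y$. Choose an extension to
$\widetilde G^y$. Its character, restricted to the compact elements of the outer coset and
extended by zero to the other classes of $y$, is an element $\Theta_\Pi\in\DD_m$. We have
$$(\Theta_\Pi)_F(x,y)=\Tr\bigl(x,\Pi^{U_F^y}\bigr).$$
Let $\RR_m\subset\DD_m$ be the span of the $\Theta_\Pi$ with $\Pi$ of depth $\leq r$.

If $x$ and $y$ stabilize a facet $F$, put
$$\epsilon_F(x,y)=(-1)^{\dim F^{x,y}}=(-1)^{\dim F^y}\det(x\,|\,F^y).$$
Here $\det$ is the determinant of the linear part of the isometry $x$. The first
expression shows that $\epsilon_F$ is invariant under $N_m$ and $\iota$. The second shows
that, for fixed $y$, it is a linear character of $\widetilde P_F^y$ up to a sign.

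\begin{proposition}\label{characters}
An element of $\RR_m$ is determined by its truncations $\theta_F$, $F\in\FF_0$. Moreover
$\Sh_m\RR_m=\RR_0$.
\end{proposition}

\begin{proof}
For $\theta\in\DD_m$, $F\in\FF$ and $n\geq0$, define a function on $X_m(\hat P_F)$ by
$$\theta^{F,n}(x,y)=\sum_{F'}\epsilon_{F'}(x,y)\,\theta_{F'}(x,y).$$
The sum is over the finitely many facets $F'\subset\Sigma_{F,n}$ which are stable under $x$
and $y$. Let $\RR'_m$ be the space of those $\theta$ whose restriction to each
$X_m(\hat P_F)$ is the weak limit of the $\theta^{F,n}$. An element of $\RR'_m$ is determined
by its truncations. A pair and its image under $N_m$ generate the same group, so
Proposition~\ref{descent} gives $\Sh_m\RR'_m=\RR'_0$. It suffices to prove that
$\RR_m=\RR'_m$.

Let $\theta=\Theta_\Pi$ with $\Pi$ of depth $\leq r$. Let $\Pi_n$ be the sum of the spaces
$\Pi^{U_{F'}^y}$ for the $y$-stable facets $F'\subset\Sigma_{F,n}$. By (H1) and the Hopf trace
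formula, $\theta^{F,n}(x,y)$ is the trace of $x$ on $\Pi_n$. The $\Pi_n$ exhaust $\Pi$. A locally
constant measure on $\widetilde P_F^y$ acts on $\Pi$ with finite rank, so its traces on $\Pi$ and
on $\Pi_n$ agree for large $n$. Thus $\RR_m\subset\RR'_m$.

Conversely, let $\theta\in\RR'_m$. By Lemma~\ref{density} of the appendix, some element of
$\RR_m$ has the same truncations. It lies in $\RR'_m$, so it is equal to $\theta$.
\end{proof}

\subsection{The Euler--Poincar\'e pairing}

For $\theta,\theta'\in\RR_m$ put
\begin{equation}\label{EP}
[\theta,\theta']=\sum_{F\in\FF_0}\cyc{\epsilon_F\theta_F,\theta'_F}.
\end{equation}

\begin{proposition}\label{isometry}
The map $\Sh_m$ preserves this form. If $\Pi,\Pi'$ are stable irreducible representations of
depth $\leq r$ of the same group $G^y$, and $x$ is in the outer coset, then
$$[\Theta_\Pi,\Theta_{\Pi'}]=\sum_i(-1)^i\Tr\bigl(x,\Ext^i_{G^y}(\Pi',\Pi)\bigr).$$
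In particular the form is positive semi-definite, and the $\Theta_\Pi$ for the stable discrete
series of depth $\leq r$ are orthonormal.
\end{proposition}

\begin{proof}
The first assertion follows from Proposition~\ref{descent} and the invariance of $\epsilon_F$.

Apply $\Hom_{G^y}(-,\Pi)$ to the resolution (H1) of $\Pi'$. We get a finite-dimensional complex on
which $\widetilde G^y/G^y$ acts. It has one summand for each $G^y$-orbit of $y$-stable facets $F$,
namely the $P_F^y$-invariants of $\Hom(\Pi'^{\,U_F^y},\Pi^{U_F^y})$ twisted by the orientation
character of $F^y$.

Only the orbits which are stable under $x$ contribute to the trace. The contribution of such an
orbit, with its sign, is the mean value of
$\epsilon_F(\Theta_\Pi)_F\overline{(\Theta_{\Pi'})_F}$ over the outer coset of $\widetilde P_F^y$.
As $y$ runs over its $\Gb$-classes, these orbits correspond bijectively to the pairs formed by
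some $F\in\FF_0$ and a $P_F$-class of elements $y$ occurring in $X_m(\hat P_F)$. This gives the
formula.

For $m=0$, that is for $m=1$ through $\iota$, we obtain the usual Euler--Poincar\'e pairing. It is
positive semi-definite by (H3). The same then holds for all $m$, because $\Sh_m$ is an isometry.
The last assertion follows from (H2) and Schur's lemma.
\end{proof}

By (H3), the quotient of $\RR_0$ by the radical is the space $\Rb$ of the introduction. A regular
elliptic element lies in no proper parabolic subgroup, so the elements of $\Rb$ define functions on
the regular elliptic set. Characters are locally constant on the regular semisimple
set~\cite{HC}. Hence Propositions~\ref{descent}, \ref{characters} and~\ref{isometry} prove
Theorem~\ref{main}(1).

\section{Consequences}

We identify $\RR_0$ with the space of its truncations, which are functions on a finite set. The
group $\Aut(\C)$ permutes the irreducible representations of depth $\leq r$. So this space and the
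form~(\ref{EP}) satisfy the hypotheses of Lemma~\ref{kron}. From now on $e$ is the least common
multiple of the $e(\hat P_F/U_F)$, $F\in\FF_0$.

\subsection{Finiteness of the descents}

\begin{theorem}\label{finite}
The classes in $\Rb$ of the $\Sh_m\Theta_\Pi$, for all $m\geq1$ and all stable irreducible $\Pi$ of
depth $\leq r$, lie on finitely many lines.
\end{theorem}

\begin{proof}
Let $l$ be the absolute rank of $\Galg$ and $w$ the order of its absolute Weyl group. We recall
three standard facts~\cite{Be,Ca}. A representation induced from an irreducible supercuspidal one
has length at most $w$. The supercuspidal part of a Jacquet module of an irreducible representation
has length at most $w$. A supercuspidal block of a Levi subgroup is the module category of an
Azumaya algebra on a torus of dimension at most $l$, so its irreducible objects have $\Ext$ groups
of dimension at most $2^l$.

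Let $\beta_i$ be the supremum of $\dim\Ext^i_{G^y}(\Pi,\Pi')$ over all $m$, $y$ and irreducible
$\Pi,\Pi'$. Embed $\Pi'$ in a representation $I$ induced from a supercuspidal one. Frobenius
reciprocity gives $\dim\Ext^i(\Pi,I)\leq2^lw$. The long exact sequence then gives
$\beta_i\leq2^lw+w\beta_{i-1}$. Also $\beta_i=0$ for $i>l$. By Proposition~\ref{isometry}, the norms
$[\Theta_\Pi,\Theta_\Pi]$ are bounded independently of $m$ and $\Pi$.

Representations with different classes of $y$ or different supercuspidal supports are orthogonal.
So, for each $m$, at most $w\dim\Rb$ representations $\Pi$ have a non-zero class. They are permuted by
$\Aut(\C)$.

Choose irreducible representations $\pi_1,\dots,\pi_d$ over $E$ which give a basis of $\Rb$, and put
$c_i=[\Sh_m\Theta_\Pi,\Theta_{\pi_i}]$. By~(\ref{EP}) we have $ec_i\in\A$. By the Cauchy--Schwarz
inequality, all conjugates of $c_i$ are bounded independently of $m$ and $\Pi$. The number
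$c_i\overline{c_k}$ does not depend on the extension of $\Pi$, so its degree over $\Q$ is bounded as
well. Hence only finitely many matrices $(c_i\overline{c_k})$ occur. Such a matrix determines the class
of $\Sh_m\Theta_\Pi$ up to a scalar.
\end{proof}

\subsection{Almost characters}

For $m\geq1$ put
$$\Lambda_m=\{\theta\in\RR_0\mid\theta_F\in L_m(\hat P_F/U_F)\text{ for all }F\in\FF_0\}.$$

\begin{theorem}\label{lattice}
There is an integer $m_0$ dividing a power of $e$ with the following properties.
\begin{enumerate}
\item The module $\Lambda_m$ depends only on $m$ modulo $m_0$.
\item It contains $\Sh_m\Theta_\Pi$ for every stable irreducible $\Pi$ of depth $\leq r$, and the form
$[\ ,\ ]$ takes values in $\A$ on it.
\item The vectors of norm $1$ in the image of $\Lambda_m$ in $\Rb$ are the multiples, by roots of unity,
of the elements of a finite orthonormal set $\mathcal U_m$.
\item The map $\Pi\mapsto\Sh_m\Theta_\Pi$ induces an injection from the set of stable discrete series of
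depth $\leq r$ in degree $m$ into $\mathcal U_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Theorem~\ref{period} to the finitely many groups $\hat P_F/U_F$, $F\in\FF_0$.

For fixed $y$, the truncation $(\Theta_\Pi)_F$ is the character of a finite-dimensional representation
of the finite group $\widetilde P_F^y/U_F^y$. So $\Sh_m\Theta_\Pi\in\Lambda_m$. Multiplication by
$\epsilon_F$ preserves $L_m(\hat P_F/U_F)$, because $\epsilon_F$ is a linear character up to sign. This
module has an orthonormal basis. So each term of~(\ref{EP}) lies in $\A$, which proves (2).

Now (3) follows from Lemma~\ref{kron}, since $\Rb$ has finite dimension. Statement (4) follows from (3)
and Proposition~\ref{isometry}.
\end{proof}

This proves Theorem~\ref{main}(3). Note that the set of prime factors of $e$ lies in a finite set which
does not depend on $r$, because $U_F^{(0)}$ is pro-unipotent.

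We say that $R\in\mathcal U_{m_0}$ is an \emph{almost character} if, for every $n$, it is the descent of a
discrete series in some degree divisible by $n$, up to a root of unity. Each of the finitely many other
elements of $\mathcal U_{m_0}$ is absent from all the multiples of some integer. Therefore, when $m$ is
sufficiently divisible, every stable discrete series of depth $\leq r$ descends to an almost character
times a root of unity.

\subsection{Roots of unity associated to the almost characters}

The twisting map $t=N_1\circ\iota$ defines the \emph{twisting operator} $t^*$ on $\RR_0$. It is
$\Sh_1^{-1}$ followed by the identification $\iota$. So it is an isometry, and it acts on $\Rb$.

\begin{theorem}\label{roots}
For every almost character $R$ there is a root of unity $\omega_R$ such that $t^*R=\omega_RR$.
\end{theorem}

\begin{proof}
Lift $R$ to an element of $\Lambda_{m_0}$, whose truncations take values in some field $\Q(\mu_n)$. Choose
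$m$ divisible by $n$ and by $e$, and a stable discrete series $\Pi$ in degree $m$, such that
$\theta=\Sh_m\Theta_\Pi$ has class $\zeta R$ for a root of unity $\zeta$. As $m+1$ is prime to $me$, there is
$\tau\in\Aut(\C)$ which acts on $\mu_{me}$ as the $(m+1)$-th power. It fixes $\mu_n$, hence it fixes $R$.

Let $(x,y)\in X_m(\hat P_F/U_F)$ and $\gamma=x^my^{-1}$. Since $\gamma^m=1$, we have
$$N_m(x\gamma,y)=(x\gamma,\gamma)=t\bigl(N_m(x,y)\bigr).$$
Moreover $x\gamma\equiv x^{m+1}$ modulo $\cyc y$, and $x$ has order dividing $me$ in
$\widetilde P_F^y/U_F^y$. Therefore
$$(t^*\theta)_F(x,\gamma)=\Tr\bigl(x^{m+1},\Pi^{U_F^y}\bigr)=\tau\bigl(\theta_F(x,\gamma)\bigr).$$
So $t^*\theta=\tau\theta$. The radical is stable under $\tau$, and we obtain $\zeta\,t^*R=\tau(\zeta)R$.
\end{proof}

The proof of Theorem~\ref{main} is now complete.

\subsection{Fourier matrices}

Let $R$ run over the almost characters, and let $\pi$ run over the discrete series of depth $\leq r$ of the
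pure inner forms of $\Galg$ over $E$. We call $\bigl([R,\Theta_\pi]\bigr)$ the \emph{Fourier matrix} in depth
$\leq r$. It is a finite matrix, well defined up to multiplication of its rows by roots of unity. By~(\ref{EP})
its entries lie in $e^{-1}\A$. Its rows and columns have norm at most $1$. It need not be square, because the
discrete series do not span $\Rb$ in general. Its indecomposable blocks divide the representations $\pi$ into
\emph{families}, and a family may meet several inner forms.

\begin{example}\rm
Let $\Galg={\rm PGL}_2$ and let $m$ be even. Let $\kappa:\hat G\to\Z/2\Z$ be the valuation of the determinant,
with $\kappa(\s)=0$, and put $\eta=(-1)^\kappa$. The group $G^y$ is split if $\kappa(y)=0$ and compact if
$\kappa(y)=1$. Let $\St$ be its Steinberg representation, which is trivial in the compact case. Modulo the radical,
$\Theta_{\St}$ is a constant $\pm1$.

If $N_m(x,y)=(x,\gamma)$, then $\kappa(\gamma)=\kappa(y)$. So the four representations $\eta^a\St$, with
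$a\in\Z/2\Z$ and $\kappa(y)=c\in\Z/2\Z$, descend up to roots of unity to the functions
$$R_{a,c}(x,\gamma)=\begin{cases}(-1)^{a\kappa(x)}&\text{if }\kappa(\gamma)=c,\\0&\text{otherwise.}\end{cases}$$
We find $\omega_{R_{a,c}}=(-1)^{ac}$. The corresponding family consists of $\St$ and $\eta\St$ for both inner forms
over $E$. Its Fourier matrix has size $4$ and entries $\pm\frac12$. Up to signs and order, this is Lusztig's matrix
for the group of order $2$, with the usual roots of unity $1,1,1,-1$.
\end{example}

\section*{Appendix}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

We prove the density statement used in Proposition~\ref{characters}. It is a twisted form, on the compact elements,
of Kazhdan's density theorem; compare~\cite{Kz,Da,CH}. The argument below works in every characteristic.

\begin{lemma}\label{density}
For every $\theta\in\DD_m$ there is $\theta'\in\RR_m$ such that $\theta'_F=\theta_F$ for all $F\in\FF$.
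\end{lemma}

\begin{proof}
We may assume that $m\geq1$, and treat one class of $y$ at a time. The truncations lie in a space of finite
dimension. A linear form on this space is given by a measure $f=\sum f_F$ on $\widetilde G^y$. Here the sum is
finite, and $f_F$ is a central element of the group algebra of $\widetilde P_F^y/U_F^y$ supported on the outer
coset. We suppose that $f$ vanishes on $\RR_m$, and we have to show that $\theta(f)=0$.

The measure $f$ has trace zero on every irreducible representation of $\widetilde G^y$. Indeed, if the restriction
to $G^y$ is reducible, then the character vanishes on the outer coset. If it is irreducible of depth $>r$, then $f$
acts by zero.

Let $K$ be a compact open subgroup contained in the groups $U_F^y$ involved. Let $H$ be the Hecke algebra of
$(\widetilde G^y,K)$. Then $f$ is a linear combination of idempotents of $H$. By Bernstein's theorem~\cite{Be}, $H$
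is a finite module over a finitely generated central subalgebra $Z$. One takes for $Z$ the image of the
$\widetilde G^y/G^y$-invariants of the Bernstein centre of $G^y$.

Let $\mathfrak m$ be a maximal ideal of $Z$. The completion $H_{\mathfrak m}$ is semiperfect. For each simple
$H_{\mathfrak m}$-module $S$ choose a primitive idempotent $i_S$ belonging to $S$. Any idempotent $i$ is a sum of
conjugates of the $i_S$, in which $i_S$ occurs $\dim iS$ times. Hence
$$f\equiv\sum_S\Tr(f,S)\,i_S=0\pmod{[H_{\mathfrak m},H_{\mathfrak m}]}.$$
So $f$ vanishes in every completion of the finite $Z$-module $H/[H,H]$, and therefore $f\in[H,H]$.

Finally, extend $\theta$ by zero to $\widetilde G^y$. It is invariant under conjugation, so it vanishes on
commutators. Thus $\theta(f)=0$.
\end{proof}

\end{document}
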